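\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Imm}{\operatorname{Imm}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\N{{\mathbb N}}
\newcommand\D{{\mathbb D}}
\newcommand\Sy{{\mathbb S}}

\begin{document}

\title{On the local bendability of surfaces of finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every integer $k\ge2$ a generic $C^k$ surface in $\R^3$ has no bendable piece: every isometric $C^k$ immersion of a connected open subset, however small, comes from an isometry of $\R^3$, and every $C^k$ infinitesimal bending of such a subset is trivial. Thus the classical theorem that a smooth surface can be bent near any point of nonzero curvature fails in each class $C^k$, for both signs of the curvature. For negative curvature, a lacunary series gives explicit examples in every H\"older class $C^s$, $s>2$.
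\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}
The basic local question in the theory of bendings is whether a small enough piece of a surface can be deformed without stretching. Let $\Sigma$ be a smooth $2$-manifold without boundary, $f:\Sigma\to\R^3$ an immersion, and $U\subset\Sigma$ a connected open set. The question concerns the solutions $u,w:U\to\R^3$ of
\begin{align}
\label{E:iso}
 \partial_iu\cdot\partial_ju&=\partial_if\cdot\partial_jf\,,\\
\label{E:inf}
 \partial_if\cdot\partial_jw+\partial_jf\cdot\partial_iw&=0\,,
\end{align}
which are the isometric immersions and the infinitesimal bendings of the piece $f|_U$. The trivial solutions are $u=Rf+c$ and $w=Sf+c$, with $R$ orthogonal, $S$ skew-symmetric and $c\in\R^3$.

If $f$ is analytic or $C^\infty$, both systems have nontrivial solutions of the same class near every point where the Gauss curvature $K$ is nonzero. This goes back to Darboux and Levi \cite{Levi}; see \cite{Sabitov,Spivak,HanHong}. Efimov \cite{Efimov} discovered analytic surfaces that cannot be bent analytically near a planar point, and Usmanov \cite{Usmanov} proved infinitesimal rigidity in the class $C^\infty$ near certain isolated planar points. In these examples the rigidity is tied to one exceptional point, and small pieces elsewhere remain bendable.

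For surfaces of finite smoothness the classical results are less complete. If $K>0$ the problem is elliptic, and there are local bendings as regular as the surface in the classes $C^{k,\alpha}$ ($k\ge2$, $0<\alpha<1$) and $W^{3,p}$ ($2<p<\infty$), see \cite{Sabitov,Klimentov}. This leaves out the classes $C^k$, and in particular $C^2$, the natural class for the theory of curvature. If $K<0$ the problem is hyperbolic, and the known constructions give deformations that are less regular than the surface, see \cite{HartmanWintner,Sabitov,HanHong}. One is left with the question whether a surface of class $C^t$, $2\le t<\infty$, can be bent \emph{within the class $C^t$} near its points of nonzero curvature.

As far as we know, this has remained undecided in all the cases just left out, and no surface with continuous curvature was known to be rigid on all of its open subsets. We show that the answer is negative in every one of these cases. Here is the simplest instance.

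\begin{proposition}\label{P:sphere}
Arbitrarily $C^2$ close to the unit sphere there is a convex $C^2$ surface with $K>0$ on which every connected open subset is determined by its metric, up to congruence, among all $C^2$ surfaces.
\end{proposition}

For non-integer $t$ we write $C^t$ for the H\"older class $C^{\lfloor t\rfloor,t-\lfloor t\rfloor}$, understood locally on open sets. We call $f$ \emph{totally $C^t$ rigid} if, for every connected open $U\subset\Sigma$, all solutions of \eqref{E:iso} and of \eqref{E:inf} in $C^t(U;\R^3)$ are trivial. There is no boundary condition, and $u$ is not assumed to be close to $f$. The space $\Imm^k(\Sigma)$ of $C^k$ immersions into $\R^3$ carries the strong Whitney topology. It is a Baire space in which the smooth immersions are dense \cite[Ch.~2]{Hirsch}.

\begin{theorem}\label{T:main}
For every surface $\Sigma$ and every integer $k\ge2$, the totally $C^k$ rigid immersions form a residual, hence dense, subset of $\Imm^k(\Sigma)$.
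\end{theorem}

For negative curvature there are explicit examples, also in H\"older classes, and they exhibit a definite loss of derivatives. Let $\D$ be the open unit disk.

\begin{theorem}\label{T:saddle}
For every real $s>2$, the function $h\in C^s(\overline\D)$ defined in \eqref{E:h} has a graph with $K<0$ that is totally $C^t$ rigid for all $t\in(2,s]$ with
\begin{equation}\label{E:st}
 t+\tfrac12\min\{1,t-2\}>s\,.
\end{equation}
\end{theorem}

Condition \eqref{E:st} always admits $t=s$, and for $s\ge\frac72$ it reads $t>s-\frac12$. We do not claim that this loss is optimal.

\begin{remark}\label{R:sharp}
Theorem~\ref{T:main} is false for $k=\infty$ by the results quoted above, and for $k=1$ by the Nash--Kuiper theorem \cite{Kuiper}. For real $t\ge2$, the two theorems and the elliptic theory together decide the question: local bendability in the class $C^t$ holds for all $C^t$ surfaces with $K>0$ exactly when $t$ is not an integer, and for no $t$ does it hold for all $C^t$ surfaces with $K<0$.
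\end{remark}

\begin{remark}\label{R:closed}
Taking $U=\Sigma$, we see that a generic closed connected $C^k$ surface of any topological type is infinitesimally rigid and determined by its metric in the class $C^k$. This is a differentiable counterpart of Gluck's theorem on generic polyhedral spheres \cite{Gluck}. Unique determination of closed convex surfaces is classical and needs no genericity \cite{Pogorelov}, but it can fail for smooth tight surfaces \cite{GQRZ}. What is new in Proposition~\ref{P:sphere} is that it persists on every connected open subset.
\end{remark}

Proposition~\ref{P:sphere} is the case $\Sigma=S^2$, $k=2$ of Theorem~\ref{T:main}, because every immersion that is $C^2$ close to the standard one is a convex embedding with $K>0$.

Theorem~\ref{T:saddle} is proved in Sections~\ref{S:sep} and~\ref{S:saddle}. It uses the technique of separating functions of Filonov \cite{Filonov} and Costabel \cite{Costabel}: a lacunary series can be so rough at every point that it satisfies no nontrivial linear relation with more regular coefficients. From \cite{Costabel} we take the combination of doubly exponential frequencies with geometric weights, and the way a single term is isolated. Here the relation is the Gauss equation, and the extra regularity is available only in the characteristic directions of the unknown surface. We reach these directions with circular waves, wave packets \cite{CordobaFefferman} and a simple form of Bony's paralinearization \cite{Bony}.

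Theorem~\ref{T:main} is proved in Sections~\ref{S:model} and~\ref{S:generic} by blowing up to a model problem in the plane. In the elliptic case the obstruction is the familiar logarithmic failure of sup norm estimates, compare \cite{deLeeuwMirkil}. In the hyperbolic case with $k=2$ we use an energy increment, which is related to the stretching arguments of Burago--Kleiner \cite{BuragoKleiner} and McMullen \cite{McMullen} for the prescribed Jacobian equation.

\section{A separating function for the Gauss equation}\label{S:sep}
Let $\Sy$ be the space of real symmetric $2\times2$ matrices. All tensors are measured in the Euclidean norm. For $A,B\in\Sy$, $\xi\in\R^2$ and an $\Sy$-valued function $\beta$ we put
\begin{gather*}
 [A,B]=A_{11}B_{22}+A_{22}B_{11}-2A_{12}B_{12}\,,\qquad A[\xi]=[A,\xi\otimes\xi]\,,\\
 (\curl\beta)_j=\partial_1\beta_{2j}-\partial_2\beta_{1j}\qquad(j=1,2),
\end{gather*}
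with derivatives in the sense of distributions. Then $[A,A]=2\det A$, and the quadratic form $A[\xi]$ has determinant $\det A$. For $\xi\ne0$ and a real or complex symmetric matrix $Y$,
\begin{equation}\label{E:symbol}
 \xi_1Y_{2j}-\xi_2Y_{1j}=0\ \text{ for } j=1,2
 \quad\iff\quad Y\text{ is a multiple of }\xi\otimes\xi\,.
\end{equation}

To treat \eqref{E:iso} and \eqref{E:inf} together, we let $G$ be one of two quadratic forms on $\Sy\times\Sy$, each with two associated linear maps $P,Q$:
\begin{align*}
 \text{(I)}\qquad G(b,\beta)&=\det\beta-\det b\,,& P(b,\beta)&=\beta\,,& Q(b,\beta)&=b\,;\\
 \text{(II)}\qquad G(b,\beta)&=[b,\beta]\,,& P(b,\beta)&=b\,,& Q(b,\beta)&=-\beta\,.
\end{align*}
In both cases $|G(X,Y)|\le\frac12(|X|^2+|Y|^2)$ and
\begin{equation}\label{E:expand}
 G(b+X,\beta+Y)=G(b,\beta)+[P(b,\beta),Y]-[Q(b,\beta),X]+G(X,Y)\,.
\end{equation}
Consider a pair with $G(b,\beta)=0$ and $\det b\ne0$. We call it \emph{nontrivial} if $\beta\ne\pm b$ in case (I), and if $\beta\ne0$ in case (II). One checks at once that
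\begin{equation}\label{E:nontriv}
 \det P(b,\beta)=\det b\,,\qquad
 (b,\beta)\text{ is nontrivial}\iff Q(b,\beta)\notin\R\,P(b,\beta)\,.
\end{equation}

Fix $s>2$. Let $(p_j)$ be a sequence of rational points of $\D$ in which every such point occurs infinitely often, and define
\begin{equation}\label{E:h}
 h(x)=x_1x_2+\kappa\sum_{j=1}^\infty2^{-j}\lambda_j^{-s}
 \cos\big(\tfrac12\lambda_j|x-p_j|^2\big)\,,\qquad\lambda_j=2^{2^j}.
\end{equation}
For each $\sigma\ge0$ the $j$th cosine has norm at most $C_\sigma\lambda_j^\sigma$ in $C^\sigma(\overline\D)$. Hence the series converges in $C^s(\overline\D)$. We fix $\kappa>0$ so small that $\det D^2h<0$ on $\overline\D$.

We test $h$ with wave packets. Let $V\subset\D$ be open, $x_0\in V$, $\xi\in\R^2\setminus\{0\}$, and let $\vartheta\in C_0^\infty(V)$ equal $1$ near $x_0$. Choose $\widehat\chi\in C_0^\infty(\D)$ nonnegative and nonzero, and set $\chi(y)=\int\widehat\chi(\zeta)e^{iy\cdot\zeta}d\zeta$. For large $\lambda$ define
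\[
 T_\lambda a=\int\vartheta\,a\,\chi_\lambda\,dx\,,\qquad
 \chi_\lambda(x)=\lambda\,\chi\big(\lambda^{1/2}(x-x_0)\big)\,e^{-i\lambda\xi\cdot(x-x_0)}\,.
\]

\begin{lemma}\label{L:packet}
Let $\tau>0$ and $\gamma=\frac12\min\{1,\tau\}$. As $\lambda\to\infty$, the following hold.

{\rm(i)} $|T_\lambda a|\le C_\sigma\lambda^{-\sigma}\|\vartheta a\|_{C^\sigma}$ for every $\sigma\ge0$.

{\rm(ii)} If $a,a'\in C^\tau(V)$ vanish at $x_0$, then $T_\lambda(aa')=O(\lambda^{-\tau-\gamma})$.

{\rm(iii)} If $\beta$ and $\curl\beta$ belong to $C^\tau(V)$, and $A\in\Sy$ satisfies $A[\xi]=0$, then $[A,T_\lambda\beta]=O(\lambda^{-\tau-1/2})$.
\end{lemma}
\begin{proof}
The functions $\chi_\lambda$ are bounded in $L^1$. Their $L^1$ norm outside any neighborhood of $x_0$ decays faster than any power of $\lambda$, and for large $\lambda$ they contain only frequencies of modulus greater than $\lambda|\xi|/2$. Using a smooth Fourier cutoff equal to $1$ near the origin, split $\vartheta a=a_\flat+a_\sharp$, where $a_\flat$ has frequencies of modulus at most $\lambda|\xi|/4$ and
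\[
 \|a_\sharp\|_\infty\le C_\sigma\lambda^{-\sigma}\|\vartheta a\|_{C^\sigma}\,.
\]
Then $\int a_\flat\chi_\lambda=0$, which gives (i).

In (ii) we may replace $\vartheta aa'$ by
\[
 (\vartheta a)(\vartheta a')=a_\flat a'_\flat+\vartheta a\,a'_\sharp+a_\sharp\,\vartheta a'-a_\sharp a'_\sharp\,,
\]
since the two functions agree near $x_0$. The first term contributes $0$ and the last one $O(\lambda^{-2\tau})$. The middle terms contribute $O(\lambda^{-\tau-\gamma})$, because $|\vartheta a|+|\vartheta a'|\le C|x-x_0|^{2\gamma}$ and $\int|x-x_0|^{2\gamma}|\chi_\lambda|\,dx=C\lambda^{-\gamma}$.

For (iii), integrate by parts and use (i), which also holds with $\partial_l\chi$ in place of $\chi$:
\[
 T_\lambda(\curl\beta)_j=i\lambda\big(\xi_1T_\lambda\beta_{2j}-\xi_2T_\lambda\beta_{1j}\big)+O(\lambda^{1/2-\tau})\,.
\]
The left side is $O(\lambda^{-\tau})$. By \eqref{E:symbol}, the distance from $T_\lambda\beta$ to the line $\C\,\xi\otimes\xi$ is therefore $O(\lambda^{-\tau-1/2})$, and $[A,\cdot\,]$ vanishes on this line.
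\end{proof}

\begin{lemma}\label{L:rough}
Suppose that $p=x_0-\xi$ is a rational point of $\D$, and let $A\in\Sy$. There is $c_0>0$ such that, as $j\to\infty$ through the indices with $p_j=p$,
\[
 2^j\lambda_j^{s-2}\,\big|[A,T_{\lambda_j}D^2h]\big|\longrightarrow c_0\,|A[\xi]|\,.
\]
\end{lemma}
\begin{proof}
Write $\lambda=\lambda_j$ and $h=h_-+h_j+h_+$, where $h_j$ is the $j$th term of the series, including the factor $\kappa$, and $h_+$ is the sum of the later terms. Then
\[
 \|D^2h_-\|_{C^{s-1}}\le C\lambda_{j-1}=C\lambda^{1/2},\qquad
 \|D^2h_+\|_\infty\le C\lambda_{j+1}^{2-s}=C\lambda^{2(2-s)}.
\]
Since $2^j=\log_2\lambda$, Lemma~\ref{L:packet}(i) shows that $T_\lambda D^2h_\pm=o(2^{-j}\lambda^{2-s})$. Next,
\[
 2^j\lambda^{s-2}D^2h_j=-\kappa\,(x-p)\otimes(x-p)\cos\big(\tfrac12\lambda|x-p|^2\big)+O(\lambda^{-1})\,.
\]
In the variable $y=\lambda^{1/2}(x-x_0)$ the phase is $\frac12\lambda|\xi|^2+\lambda^{1/2}\xi\cdot y+\frac12|y|^2$. Writing the cosine as a sum of two exponentials and applying the Riemann--Lebesgue lemma to one of them, we find
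\[
 2^j\lambda^{s-2}\,T_\lambda D^2h_j
 =-\frac\kappa2\,e^{i\lambda|\xi|^2/2}\,\xi\otimes\xi\int\chi(y)e^{i|y|^2/2}dy+o(1)\,.
\]
The integral equals $2\pi i\int\widehat\chi(\zeta)e^{-i|\zeta|^2/2}d\zeta$. This is nonzero because $\cos(|\zeta|^2/2)>0$ on $\D$.
\end{proof}

\begin{proposition}\label{P:sep}
Let $0<\tau\le s-2<\tau+\frac12\min\{1,\tau\}$, and let $V\subset\D$ be open. If $\beta$ and $\curl\beta$ belong to $C^\tau(V)$ and $G(D^2h,\beta)=0$ in $V$, then the pair $(D^2h,\beta)$ is nontrivial at no point of $V$.
\end{proposition}
\begin{proof}
Write $P_x$ and $Q_x$ for the values of $P$ and $Q$ at $(D^2h(x),\beta(x))$. We first show that for $x_0\in V$ and every rational point $p\ne x_0$ of $\D$,
\begin{equation}\label{E:null}
 P_{x_0}[x_0-p]=0\quad\Longrightarrow\quad Q_{x_0}[x_0-p]=0\,.
\end{equation}
Put $X=D^2h-D^2h(x_0)$ and $Y=\beta-\beta(x_0)$. By \eqref{E:expand},
\[
 [Q_{x_0},X]=[P_{x_0},Y]+G(X,Y)\quad\text{in }V.
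\]
Apply $T_\lambda$ with $\xi=x_0-p$. If $P_{x_0}[\xi]=0$, the three parts of Lemma~\ref{L:packet} give $[Q_{x_0},T_\lambda D^2h]=O(\lambda^{-\tau-\gamma})$. As $\tau+\gamma>s-2$, Lemma~\ref{L:rough} yields $Q_{x_0}[\xi]=0$.

Now fix $x\in V$. Since $\det P_x<0$, the form $P_x[\,\cdot\,]$ has two distinct null lines. Let $\xi_*$ be a unit vector on one of them, and let $I$ be a short arc of the unit circle centered at $\xi_*$. The form has opposite signs at the ends of $I$. The same is true of the continuous function $\xi\mapsto P_{p+r\xi}[\xi]$ if $p$ is a rational point close to $x$ and $r>0$ is small. So this function vanishes at some $\xi\in I$, and \eqref{E:null} gives $Q_{p+r\xi}[\xi]=0$. Letting $p\to x$ and $r\to0$, and then shrinking $I$, we obtain $Q_x[\xi_*]=0$.

Thus $Q_x[\,\cdot\,]$ vanishes on both null lines of $P_x[\,\cdot\,]$. Hence $Q_x\in\R P_x$, and \eqref{E:nontriv} finishes the proof.
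\end{proof}

\section{A saddle surface without bendable pieces}\label{S:saddle}
Fix a countable atlas of $\Sigma$. For a $C^t$ immersion $f$, $t\ge2$, we denote in each chart by $g$ the metric, by $\nu$ the unit vector in the direction $\partial_1f\times\partial_2f$, by $b_{ij}=\nu\cdot\partial_{ij}f$ the second fundamental form, and by $\Gamma^l_{ij}$ the Christoffel symbols. Both $b$ and $\Gamma$ are of class $C^{t-2}$. The tensor $\beta=b$ satisfies the Codazzi equations
\begin{equation}\label{E:Codazzi}
 (\curl\beta)_j=\Gamma^l_{1j}\beta_{2l}-\Gamma^l_{2j}\beta_{1l}\,,
\end{equation}
with summation over repeated indices. The Gauss equation
\[
 \det b+g_{lm}\big(\Gamma^l_{11}\Gamma^m_{22}-\Gamma^l_{12}\Gamma^m_{12}\big)
 =\partial_{12}g_{12}-\tfrac12\partial_{22}g_{11}-\tfrac12\partial_{11}g_{22}
\]
shows that $\det b$ is determined by $g$. Both equations hold for $C^2$ immersions in the sense of distributions, as one sees by mollifying $f$.

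\begin{lemma}\label{L:reduce}
Let $f$ be a $C^t$ immersion, $t\ge2$, with $b\ne0$ everywhere and $\det b\ne0$ on a dense set. Suppose that $f$ is not totally $C^t$ rigid. Then, for one of the two forms $G$, there are an open subset $V$ of a chart and a solution $\beta\in C^{t-2}(V;\Sy)$ of \eqref{E:Codazzi} and of $G(b,\beta)=0$, such that $(b,\beta)$ is nontrivial at some point.
\end{lemma}
\begin{proof}
Assume that there is no such $\beta$. The invertible matrix $F=(\partial_1f,\partial_2f,\nu)$ is of class $C^1$ and satisfies the Gauss--Weingarten equations $\partial_iF=F\Omega_i$, where $\Omega_i$ is determined by $g$, $\Gamma$ and $b$.

Let $u\in C^t(U)$ solve \eqref{E:iso}. Its second fundamental form $\beta$ satisfies \eqref{E:Codazzi} and $\det\beta=\det b$. By assumption $\beta=\pm b$ on a dense set, hence everywhere, and the sign is locally constant because $b\ne0$. Reversing the normal of $u$ if necessary, we obtain locally a frame $\tilde F$ for $u$ with $\partial_i\tilde F=\tilde F\Omega_i$. So $R=\tilde FF^{-1}$ is locally constant, and it is orthogonal because $\tilde F^T\tilde F=F^TF$. Thus $u=Rf+c$ locally. No open piece of $f$ lies in a plane, so $R$ and $c$ are uniquely determined, and they are constant on the connected set $U$.

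Let $w\in C^t(U)$ solve \eqref{E:inf}. Locally $f+\eps w$ is an immersion for small $\eps$, and its metric is even in $\eps$. The same is then true of its Christoffel symbols and of the determinant of its second fundamental form. Denote the derivative at $\eps=0$ by a dot. It follows that $\beta=\dot b\in C^{t-2}$ satisfies \eqref{E:Codazzi} and $[b,\beta]=0$. By assumption $\dot b=0$. Hence $\dot\Omega_i=0$ and $\partial_i\dot F=\dot F\Omega_i$. So $S=\dot FF^{-1}$ is locally constant, and it is skew-symmetric because $\dot F^TF+F^T\dot F=0$. As before, $w=Sf+c$ on $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:saddle}]
For $f(x)=(x,h(x))$ we have $b=D^2h/W$ with $W=(1+|\nabla h|^2)^{1/2}\in C^{s-1}$, so that $K<0$. Put $\tau=t-2$. If $f$ were not totally $C^t$ rigid, Lemma~\ref{L:reduce} would provide a tensor $\beta\in C^\tau(V)$. By \eqref{E:Codazzi}, both $W\beta$ and $\curl(W\beta)$ belong to $C^\tau(V)$. Moreover $G(D^2h,W\beta)=W^2G(b,\beta)=0$, and $(D^2h,W\beta)$ is nontrivial at some point. In view of \eqref{E:st}, this contradicts Proposition~\ref{P:sep}.
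\end{proof}

\section{An unsolvable model problem}\label{S:model}
Fix an integer $k\ge2$, one of the forms $G$, and matrices $P_0,Q_0\in\Sy$ with
\[
 \det P_0\ne0\,,\qquad Q_0\notin\R P_0\,.
\]
Set $G_*=G$ if $k=2$ and $G_*=0$ if $k\ge3$. The model problem depends on a unit vector $\omega\in\R^2$ and on two numbers $\eta,N>0$, \emph{with the convention that $N=\eta$ if $k=2$}. Its datum is a function $\phi$ in
\[
 \mathcal B_\eps=\{\phi\in C_0^\infty(\R^2)\mid\|D^k\phi\|_\infty<\eps\}\,,
\]
and we write $X=D^2\partial_\omega^{k-2}\phi$. A \emph{solution for $\phi$} is a field $Y\in L^\infty(\R^2;\Sy)$ such that
\begin{equation}\label{E:model}
 \curl Y=0\,,\qquad|Y|\le N\,,\qquad[P_1,Y]-[Q_1,X]+G_*(X,Y)=c
\end{equation}
for some constants $c\in\R$ and $P_1,Q_1\in\Sy$ with $|P_1-P_0|\le\eta$ and $|Q_1-Q_0|\le\eta$. These constants may depend on $\phi$ and $Y$.

\begin{proposition}\label{P:model}
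There exist $\omega$ and $\eta$ such that, for all $\eps>0$ and all $N$, the problem \eqref{E:model} has no solution for some $\phi\in\mathcal B_\eps$.
\end{proposition}

We need three standard facts about bounded $\Sy$-valued fields.

(a) If $Y_n\to Y$ and $Z_n\to Z$ weak-$*$ in $L^\infty$, and their curls are bounded in $L^\infty$, then $[Y_n,Z_n]\to[Y,Z]$ weak-$*$. This is the div-curl lemma of Murat and Tartar \cite{Murat}.

(b) If $Y\in L^\infty(\R^2;\Sy)$ is curl-free, then $Y=D^2v$ for some function $v$, and $\|Y\|_{\BMO}\le C\|\tr Y\|_{\BMO}$. Indeed, the Riesz transforms $\mathcal R_i$ are bounded on $\BMO$ \cite[Ch.~IV]{Stein}, and $Y_{ij}+\mathcal R_i\mathcal R_j\tr Y$ is a harmonic function in $\BMO$, hence constant.

(c) Let $Y_\lambda$ be curl-free and uniformly bounded, and let $\psi$ be smooth with $|\nabla\psi|=1$ on an open set. On that set, every weak-$*$ limit of $Y_\lambda\cos\lambda\psi$ as $\lambda\to\infty$ has the form $a\,\nabla\psi\otimes\nabla\psi$. This follows from \eqref{E:symbol}, since $\curl(\lambda^{-1}Y_\lambda\sin\lambda\psi)\to0$ in distributions.

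\begin{proof}[Proof of Proposition~\ref{P:model} for $\det P_0>0$]
A linear change of variables with determinant $1$ preserves brackets and curl-free fields, and changes norms by bounded factors. We may therefore assume that $P_0$ is a nonzero multiple of the identity. We take $\partial_\omega=\partial_1$ and write $z=x_1+ix_2$. Constants $C$ will be independent of $\eta$, $\eps$, $N$ and of the parameters $\delta$, $J$ introduced below.

Let $\rho$ be a smooth radial function with $\rho=1$ for $|x|\le1$ and $\rho=0$ for $|x|\ge2$, and put $\rho_j(x)=\rho(2^{-j}x)$. For $J\in\N$ define
\[
 \Phi=\operatorname{Re}\big(z^{k+1}/\bar z\big)\,,\qquad
 \phi=\delta\,(\rho_{J+1}-\rho_{-1})\,\Phi\,.
\]
Since $\Phi$ is homogeneous of degree $k$, we have $|D^k\phi|\le C\delta$. Fix $\delta>0$, independently of $J$, so small that $\phi\in\mathcal B_\eps$ and $|X|\le\eta$. Suppose that $Y$ is a solution for $\phi$, and write the equation as
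\begin{equation}\label{E:frozen}
 [P_0,Y]-[Q_0,X]=c+H(X,Y)\,.
\end{equation}
The function $H$ has Lipschitz constant at most $C\eta$ on $\{|X|\le\eta,\ |Y|\le N\}$; for $k=2$ this uses $N=\eta$. By (b),
\[
 \|Y\|_{\BMO}\le C\delta+C\eta\,(\delta+\|Y\|_{\BMO})\,.
\]
For small $\eta$ we conclude that $\|Y\|_{\BMO}\le C\delta$ and $\|H(X,Y)\|_{\BMO}\le C\eta\delta$.

We test \eqref{E:frozen} with $\zeta_j=(\rho_j-\rho_{j-1})z^{-2}$, $1\le j\le J$. This function has mean zero, is supported in $2^{j-1}\le|x|\le2^{j+1}$, and is bounded by $C4^{-j}$. Hence
\begin{equation}\label{E:error}
 \Big|\int\big(c+H(X,Y)\big)\zeta_j\,dx\Big|\le C\eta\delta\,.
\end{equation}

On the support of $\zeta_j$ we have $[Q_0,X]=\delta L\Phi$, where $L=[Q_0,D^2]\,\partial_1^{k-2}$ is a homogeneous polynomial of degree $k$ in $\partial_z$ and $\partial_{\bar z}$. The coefficient $\alpha$ of $\partial_z^k$ in $L$ is nonzero, because $Q_0$ is not a multiple of the identity. Only the angular mode $2$ of $L\Phi$ contributes to $\int\zeta_jL\Phi$. The function $\Phi$ has the modes $\pm(k+2)$, and $\partial_z$ lowers the mode by one while $\partial_{\bar z}$ raises it by one. So the only contribution comes from $\partial_z^k(z^{k+1}/\bar z)=(k+1)!\,z/\bar z$, and
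\begin{equation}\label{E:drift}
 \int[Q_0,X]\,\zeta_j\,dx=\mu\delta\,,\qquad\mu=\pi\alpha\,(k+1)!\,\log2\ne0\,.
\end{equation}

Finally, $\sum_j\zeta_j=\theta z^{-2}$ with $\theta=\rho_J-\rho_0$. Write $Y=D^2v$ and $\theta z^{-2}=\theta_z/z-\partial_z(\theta/z)$. Integrating by parts twice gives
\[
 \int\Delta v\;\theta z^{-2}\,dx=4\int\big(v_{z\bar z}\,\theta_z-v_{zz}\,\theta_{\bar z}\big)\frac{dx}z\,.
\]
As $\int|\nabla\theta|\,|x|^{-1}dx\le C$, this shows that $|\sum_j\int[P_0,Y]\zeta_j|\le CN$. Together with \eqref{E:error} and \eqref{E:drift} we obtain
\[
 J\delta\,(|\mu|-C\eta)\le CN\,.
\]
If $\eta$ was chosen with $C\eta<|\mu|$, this is false for large $J$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:model} for $\det P_0<0$]
Since $Q_0\notin\R P_0$, there is a unit vector $\omega$ with $P_0[\omega]=0$ and $Q_0[\omega]\ne0$. The form $P_0[\,\cdot\,]$ changes sign at $\omega$. We can therefore choose $\eta,c_1>0$ such that, whenever $|\tilde P-P_0|\le2\eta$ and $|\tilde Q-Q_0|\le2\eta$, there is a unit vector $\xi$ with
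\begin{equation}\label{E:char}
 \tilde P[\xi]=0\,,\qquad|\tilde Q[\xi]|\ge2c_1\,,\qquad\xi\cdot\omega\ge\tfrac12\,.
\end{equation}
Suppose that \eqref{E:model} is solvable for every $\phi\in\mathcal B_\eps$. Limits as $\lambda\to\infty$ are taken along suitable subsequences.

\emph{The case $k\ge3$.} Let $\vartheta\in C_0^\infty(\R^2\setminus\{0\})$ equal $1$ on the annulus $1<|x|<2$. For a small $\delta>0$ and all large $\lambda$, the function
\[
 \phi_\lambda=\delta\lambda^{-k}\vartheta(x)\cos\big(\lambda|x|-\tfrac{k\pi}2\big)
\]
belongs to $\mathcal B_\eps$. With $\hat x=x/|x|$ we have on the annulus
\[
 X_\lambda=\delta\,(\omega\cdot\hat x)^{k-2}\,\hat x\otimes\hat x\,\cos\lambda|x|+O(\lambda^{-1})\,.
\]
Multiply the equation for $\phi_\lambda$ by $\cos\lambda|x|$ and pass to the weak limit. The constants in \eqref{E:model} are bounded, so we may assume that they converge. By (c), their limits satisfy
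\[
 a(x)\,P_1[\hat x]=\tfrac\delta2\,(\omega\cdot\hat x)^{k-2}\,Q_1[\hat x]
\]
almost everywhere on the annulus, with a bounded function $a$. This is impossible for $\hat x$ close to the vector $\xi$ that \eqref{E:char} assigns to $P_1,Q_1$.

\emph{The case $k=2$.} Now the quadratic term has to be controlled. We do so by perturbing a datum that almost maximizes a penalized energy. We may assume $\eps\le\eta$. All integrals are over the square $\square=(0,1)^2$. For $\phi\in\mathcal B_\eps$ let $E(\phi)\in[0,\eta^2]$ be the infimum of $\int|Y|^2$ over all solutions for $\phi$, and put
\[
 I(\phi)=E(\phi)-\Lambda\int|D^2\phi|^2\,,\qquad\Lambda=16(\eta^2+1)/\eps^2\,.
\]
Then $0\le I(0)\le\sup I\le\eta^2$. Let $n$ be a large integer and $0<\delta<\min\{1,\eps/(2n)\}$. Choose $\phi\in\mathcal B_\eps$ with
\begin{equation}\label{E:almostmax}
 I(\phi)\ge\sup I-\delta^2\,.
\end{equation}
For $X=D^2\phi$ this implies $\Lambda\int|X|^2\le\eta^2+1$, so the open set $\{x\in\square\mid|X(x)|<\eps/2\}$ has measure at least $\frac34$. Take a smooth function $\vartheta$ with compact support in this set, $0\le\vartheta\le1$ and $\int\vartheta\ge\frac12$. Define
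\[
 \phi_\lambda=\phi-\delta\lambda^{-2}\vartheta\sum_{j=1}^n\cos(\lambda\xi_j\cdot x)\,,\qquad
 \xi_j=\big(\cos\tfrac{\pi j}n,\sin\tfrac{\pi j}n\big)\,.
\]
Then $D^2\phi_\lambda=X+X'_\lambda$, where $X'_\lambda$ vanishes outside the support of $\vartheta$ and
\[
 X'_\lambda=\delta\,\vartheta\sum_{j=1}^n\xi_j\otimes\xi_j\cos(\lambda\xi_j\cdot x)+O(\lambda^{-1})\,.
\]
Thus $\phi_\lambda\in\mathcal B_\eps$ for large $\lambda$, $X'_\lambda\to0$ weak-$*$, and $\lim\int|X'_\lambda|^2\le n\delta^2/2$.

Choose solutions $Y_\lambda$ for $\phi_\lambda$ with $\int|Y_\lambda|^2\le E(\phi_\lambda)+\lambda^{-1}$. We may assume that their constants converge to limits $P_1,Q_1,c$, and that
\[
 Y_\lambda=Y+Y'_\lambda\,,\qquad Y'_\lambda\to0\ \text{ weak-}*\,,\qquad\int|Y'_\lambda|^2\to d^2
\]
with $d\ge0$. By (a), $Y$ is a solution for $\phi$ with the constants $P_1,Q_1,c$. In particular $\int|Y|^2\ge E(\phi)$, and so
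\[
 \sup I\ge\lim I(\phi_\lambda)\ge I(\phi)+d^2-\Lambda n\delta^2/2\,.
\]
From \eqref{E:almostmax} and $\Lambda\ge16$ we obtain
\begin{equation}\label{E:defect}
 d^2\le\Lambda n\delta^2\,.
\end{equation}

Next, subtract the equations for $Y_\lambda$ and $Y$. By \eqref{E:expand},
\begin{equation}\label{E:diff}
 [\tilde P,Y'_\lambda]-[\tilde Q,X'_\lambda]+G(X'_\lambda,Y'_\lambda)\to0\quad\text{in }L^\infty,
\end{equation}
where the measurable fields $\tilde P=P_1+P(X,Y)$ and $\tilde Q=Q_1+Q(X,Y)$ stay within $2\eta$ of $P_0$ and $Q_0$. If $n$ is large, \eqref{E:char} shows that for almost every $x$ there is an index $j$ with
\[
 |\tilde P(x)[\xi_j]|\le C/n\,,\qquad|\tilde Q(x)[\xi_j]|\ge c_1\,.
\]
Let $\xi(x)$ be the vector $\xi_j$ with the smallest such index. It is measurable and takes finitely many values. Therefore, using (c) for the second limit, we have weak-$*$ convergence
\[
 X'_\lambda\cos(\lambda\xi(x)\cdot x)\to\tfrac\delta2\,\vartheta\,\xi\otimes\xi\,,\qquad
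 Y'_\lambda\cos(\lambda\xi(x)\cdot x)\to a\,\xi\otimes\xi\,,
\]
and $\int a^2\le d^2$ by lower semicontinuity. Multiply \eqref{E:diff} by $\cos(\lambda\xi(x)\cdot x)$ and by the sign of $\tilde Q[\xi]$, integrate, and pass to the limit. With \eqref{E:defect} this gives
\[
 \frac{c_1\delta}4\le\frac{Cd}n+\frac12\Big(d^2+\frac{n\delta^2}2\Big)
 \le C\delta\sqrt{\Lambda/n}+\Lambda n\delta^2\,.
\]
The numbers $c_1$, $C$ and $\Lambda$ do not depend on $n$ or $\delta$. Choosing first $n$ large and then $\delta$ small, we reach a contradiction.
\end{proof}

\section{Generic surfaces}\label{S:generic}
We now prove Theorem~\ref{T:main}. Let $D$ run through the countably many rational disks whose closure lies in a chart of the atlas. For each $D$, the immersions with $b\ne0$ on $\overline D$ and $\det b\ne0$ somewhere in $D$ form an open subset of $\Imm^k(\Sigma)$. It is dense by the jet transversality theorem \cite[Ch.~3]{Hirsch}: among the $2$-jets of immersions, $\{b=0\}$ is a submanifold of codimension $3$, and $\{\det b=0,\ b\ne0\}$ is a hypersurface. Hence the assumptions on $b$ in Lemma~\ref{L:reduce} hold on a residual set.

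Fix $G$. For each nontrivial pair $(B,A)$, Proposition~\ref{P:model} applies to $P_0=P(B,A)$ and $Q_0=Q(B,A)$, by \eqref{E:nontriv}, and provides $\omega$ and $\eta$. We select countably many such pairs for which the open sets $\{|b-B|<\eta,\ |\beta-A|<\eta\}$ cover all nontrivial pairs. Given one of them, a disk $D$ and $N\in\N$, let $\mathcal F$ be the set of $f\in\Imm^k(\Sigma)$ for which there is a solution $\beta\in C^{k-2}(D;\Sy)$ of \eqref{E:Codazzi} and of $G(b,\beta)=0$ with
\begin{equation}\label{E:F}
 |b-B|\le\eta\,,\qquad|\beta-A|\le\eta\,,\qquad|D^j\beta|\le N\quad(0\le j\le k-2)\quad\text{in }D.
\end{equation}
This defines countably many sets $\mathcal F$. By Lemma~\ref{L:reduce} and the continuity of $b$ and $\beta$, every immersion in the residual set above that is not totally $C^k$ rigid belongs to one of them. Theorem~\ref{T:main} is therefore a consequence of the following lemma.

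\begin{lemma}\label{L:nowhere}
Each set $\mathcal F$ is nowhere dense in $\Imm^k(\Sigma)$.
\end{lemma}
\begin{proof}
Suppose that the closure of $\mathcal F$ contains a neighborhood $\mathcal O$ of some immersion $f_0$, which we may take to be smooth. Place the origin at the center of $D$. Let $b_0$ be the second fundamental form of $f_0$, and $\nu_0$ its normal at the origin. There is $\eps>0$ such that, for every $\phi\in\mathcal B_\eps$, the map $f_0+r^k\phi(\cdot/r)\nu_0$ lies in $\mathcal O$ for all sufficiently small $r>0$. Indeed, the perturbation is then supported in $D$, its derivatives of order $k$ are smaller than $\eps$, and those of lower order tend to zero with $r$. We shall construct a solution of \eqref{E:model} for each such $\phi$.

Choose $f_r\in\mathcal F$ with
\[
 f_r=f_0+r^k\phi(\cdot/r)\,\nu_0+o(1)\quad\text{in }C^k(\overline D)\text{ as }r\to0\,,
\]
and let $\nu_r,b_r,\Gamma_r,\beta_r$ be the associated quantities. The maps $f_r$ are bounded in $C^k(\overline D)$ and converge to $f_0$ in $C^{k-1}(\overline D)$. Thus $b_r$ and $\Gamma_r$ are bounded in $C^{k-2}(\overline D)$. Moreover $\partial_\omega^{k-2}b_r$ is the sum of $\nu_r\cdot D^2\partial_\omega^{k-2}f_r$ and a smooth function of the derivatives of $f_r$ of order at most $k-1$. With $X=D^2\partial_\omega^{k-2}\phi$, it follows that
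\begin{equation}\label{E:blowup}
 (\partial_\omega^{k-2}b_r)(ry)\to X(y)+(\partial_\omega^{k-2}b_0)(0)
\end{equation}
locally uniformly in $y\in\R^2$. Define
\[
 Y_r(y)=\big(\partial_\omega^{k-2}(\beta_r-A)\big)(ry)\,.
\]
By \eqref{E:F}, $|Y_r|\le\eta$ if $k=2$ and $|Y_r|\le N$ if $k\ge3$. The right side of \eqref{E:Codazzi} is bounded in $C^{k-2}$, so $\curl Y_r=O(r)$ in $L^\infty$. Along a subsequence, $Y_r$ therefore converges weak-$*$ on bounded sets to a curl-free field $Y$ on $\R^2$ with the same bound.

If $k=2$, we use \eqref{E:blowup} and (a) to pass to the limit in $G(b_r,\beta_r)=0$, and find
\[
 G\big(b_0(0)+X,\,A+Y\big)=0\,.
\]
By \eqref{E:expand} this is the equation in \eqref{E:model}, with $P_1=P(b_0(0),A)$ and $Q_1=Q(b_0(0),A)$. These are within $\eta$ of $P_0$ and $Q_0$, because $f_0\in\overline{\mathcal F}$ implies $|b_0(0)-B|\le\eta$.

If $k\ge3$, we apply $\partial_\omega^{k-2}$ to $G(b_r,\beta_r)=0$ and obtain
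\[
 \big[P(b_r,\beta_r),\partial_\omega^{k-2}\beta_r\big]-\big[Q(b_r,\beta_r),\partial_\omega^{k-2}b_r\big]=\ell_r\,,
\]
where $\ell_r$ is a sum of products of derivatives of $b_r$ and $\beta_r$ of order at most $k-3$. The functions $P(b_r,\beta_r)$, $Q(b_r,\beta_r)$ and $\ell_r$ are bounded in $C^1(D)$. After the substitution $x=ry$ they converge to constants, locally uniformly along a further subsequence. By \eqref{E:F}, the first two limits are within $\eta$ of $P_0$ and $Q_0$. Together with \eqref{E:blowup} this gives \eqref{E:model} again.

In both cases the model problem is solvable for every $\phi\in\mathcal B_\eps$, contrary to Proposition~\ref{P:model}. This proves the lemma, and with it Theorem~\ref{T:main}.
\end{proof}

\end{document}
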